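\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\def\Hom{\operatorname{Hom}}\def\End{\operatorname{End}}\def\ind{\operatorname{ind}}
\def\GL{\operatorname{GL}}\def\U{\operatorname{U}}\def\sgn{\operatorname{sgn}}
\def\sg{\operatorname{sg}}\def\an{\mathrm{an}}\def\CC{\mathbb C}
\def\AA{\mathfrak A}\def\BB{\mathfrak B}\def\HH{\mathfrak H}\def\JJ{\mathfrak J}
\def\KK{\mathfrak K}\def\XX{\mathfrak X}\def\YY{\mathfrak Y}
\def\cH{\mathcal H}\def\cJ{\mathcal J}\def\cL{\mathcal L}\def\cT{\mathcal T}
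\def\La{\Lambda}\def\Ga{\Gamma}\def\Up{\Upsilon}\def\wt{\widetilde}
\def\tth{\widetilde\theta}\def\ob{\overline\omega}\def\sv{\mathsf v}

\begin{document}
\title{The theta correspondence for cuspidal representations\\ of $p$-adic classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent For a symplectic--orthogonal or unitary dual pair over a non-archimedean local field of odd residual characteristic~$p$, we compute the first occurrence and the theta lift of every irreducible cuspidal complex representation from its type, by reduction to dual pairs over the residue field. No tameness hypothesis is made. The underlying result, on the restriction of the Weil representation to types, holds over any algebraically closed field of characteristic different from~$p$. In the same generality, we prove that the Weil representation matches the non-null endo-classes on the two sides.
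\end{abstract}

\section{Introduction}

The local theta correspondence pairs representations of two classical groups when their tensor product is a quotient of the Weil representation. Kudla's theorem on cuspidal supports~\cite{Ku86} puts the cuspidal case at the base of the theory. Given a cuspidal representation and a Witt tower, one wants to know where in the tower the representation first has a non-zero lift, and what that lift is. When the residual characteristic~$p$ is odd, every cuspidal representation of a classical group is induced from an explicit type~\cite{St08,KS}, so the problem is to say what the correspondence does to types.

Pan solved this problem in level zero, and proved that depth is preserved~\cite{Pan1,Pan2}. Loke, Ma and Savin treated epipelagic representations~\cite{LMS}. The most general result we know is that of Loke and Ma~\cite{LM}, who solve the problem for sufficiently large~$p$, in terms of Yu's data. These data involve only tamely ramified field extensions, so they miss the wildly ramified cuspidal representations which appear once the rank is large compared with~$p$. In characteristic zero there is also a description of the correspondence by Langlands parameters~\cite{AG}, but it does not identify the types. Here we solve the problem for every odd~$p$.

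Let $(V,h)$ be an $\varepsilon$-hermitian space, with isometry group $G$. A cuspidal type $(J,\kappa\otimes\tau)$ is built from a semisimple element $\beta\in\operatorname{Lie}G$ and a semisimple character $\theta$. Here $\kappa$ is a $\beta$-extension, normalised so that its determinant has $p$-power order, and $\tau$ is a cuspidal representation of a finite reductive group~$M$. Write $V=V_+\perp V_0$, with $V_0=\ker\beta$. Correspondingly $M=M_+\times M_0$ and $\tau=\tau_+\otimes\tau_0$, where $M_0$ is the product of the isometry groups of two \emph{residual spaces} of $V_0$. Let $V'_+$ be the space $V_+$ with the $(-\varepsilon)$-hermitian form $h(\beta\,\cdot,\cdot)$. Our main result is:

\begin{theoremA}[Theorem~\ref{main}]
Let $\cT$ be a Witt tower of $(-\varepsilon)$-hermitian spaces, and let $\pi$ be an irreducible genuine cuspidal complex representation of the corresponding cover of $G$. Then $\pi$ is induced from a cuspidal type $\kappa\otimes\tau_+\otimes\tau_0$, and:
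\begin{enumerate}
\item the first occurrence of $\pi$ in $\cT$ is $V'_+\perp V'_0$, where the residual spaces of $V'_0$ are the first occurrences of the two factors of $\tau_0$ in their finite Witt towers;
\item the theta lift of $\pi$ to this space is induced from the cuspidal type
\[\kappa'\otimes(\tau_+^\vee\sg_\beta)\otimes\tau'_0 .\]
Here $\kappa'$ is the normalised $\beta$-extension of a transfer of $\theta^{-1}$, the representation $\tau_0'$ is the finite theta lift of $\tau_0$, and $\sg_\beta$ is the explicit quadratic character~\eqref{sg}.
\end{enumerate}
\end{theoremA}

The types are read on the covers through the splitting given by a lattice model; see Section~\ref{exhaustion} for the conventions. The shape of the answer is the one found by Loke and Ma in the tame case.

Our second result is not restricted to cuspidal representations, nor to complex coefficients. Let $R$ be an algebraically closed field of characteristic different from $p$.

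\begin{theoremB}[Theorem~\ref{endo}]
Let $\theta,\theta'$ be self-dual semisimple $R$-characters for the two members of a dual pair, such that $\theta\otimes\theta'$ occurs in the Weil representation. Then the non-null simple blocks of $\theta$ and of $\theta'^{-1}$ are in bijection, in such a way that corresponding blocks have the same dimension and intertwine.
\end{theoremB}

Every irreducible $R$-representation of a classical group contains a self-dual semisimple character~\cite[\S8]{Dat}, and the endo-classes of its simple blocks are invariants of the representation (see~\cite{KSS,HKSS}). So Theorem~B refines Pan's preservation of depth, and extends it to $\ell$-modular representations.

We now describe the method, which comes from the work of Kurinczuk and Stevens~\cite{KS}. To compare objects attached to two non-conjugate lattice sequences, they move to a larger general linear group in which a comparison is possible (their $\dagger$-construction, which builds on~\cite{BSS}), and return by taking fixed points of a $2$-group. The resulting asymmetric intertwining theorems then reduce questions about types to level zero. A dual pair presents an extreme case of the same difficulty, since the two lattice sequences live in different spaces, with forms of opposite sign.

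We therefore apply this idea to the Weil representation itself. The pair, together with its symplectic space, is the fixed locus of an involution on a pair of general linear groups. There the Weil representation is a space of functions on $\Hom(V,V')$, and the occurrence of a pair of characters becomes an intertwining condition. This gives Theorem~B. It also lets us locate $\theta\otimes\theta'$ in the lattice model without choosing any approximation to $\beta$, so that wild ramification causes no trouble. The asymmetric intertwining theorem of~\cite{KS} then controls the $\beta$-extensions, and we arrive at a reduction to level zero:

\begin{theoremC}[Theorem~\ref{levelzero}]
Let $V'=V'_+\perp V_0'$, with $V'_0$ arbitrary, and let $(J,\kappa)$ and $(J',\kappa')$ be as above. Over any $R$, the restriction of the Weil representation to $J\times J'$ has a direct summand isomorphic to
\[(\kappa\otimes\kappa')\otimes\bigl(\ind_{M_+}^{M_+\times M_+}\sg_\beta\bigr)\otimes\ob_0,\]
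where $\ob_0$ is the finite Weil representation of $M_0\times M_0'$.
\end{theoremC}

Two further tools are borrowed: the generalised lattice model, as used in~\cite{Wa,Pan1,LM}, and the descent of characters through an involution, as used in~\cite{St01}. We do not treat quaternionic pairs or $p=2$. Theorem~A is proved only for complex representations, because its last step uses the irreducibility of theta lifts of cuspidal representations.

\section{Notation and background}

Let $F_0$ be a non-archimedean local field of odd residual characteristic $p$, of any characteristic, and let $F$ be $F_0$ or a quadratic extension. We write $\mathfrak p_0,\mathfrak p_F$ for the maximal ideals of their rings of integers. Fix a character $\psi:F_0\to R^\times$ of conductor $\mathfrak p_0$, and put $T=\operatorname{Tr}_{F/F_0}\circ\operatorname{tr}$. All representations are smooth and, until Section~\ref{exhaustion}, have coefficients in~$R$. Results of~\cite{KS} are numbered as in the arXiv version.

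\subsection{Dual pairs and lattice sequences}

Let $(V,h)$ be $\varepsilon$-hermitian and $(V',h')$ be $(-\varepsilon)$-hermitian over $F$. Put $\wt G=\GL(V)$, and let $\sigma$ be the involution of $\wt G$ whose fixed group is the full isometry group $G=\U(V)$; this is the group $G^+$ of~\cite{KS}. A prime denotes the corresponding object for $V'$. A tilde denotes an object for the general linear group, and dropping it means taking $\sigma$-fixed points.

Put $X=\Hom_F(V,V')$ and $Y=\Hom_F(V',V)$. Adjoints are defined by $h'(xv,v')=h(v,x^*v')$ and $h(yv',v)=h'(v',y^*v)$, so that $x^{**}=-x$. The symplectic $F_0$-space of the dual pair is
\[W=X,\qquad \langle x,x'\rangle=2T(xx'^*),\qquad (g,g')\cdot x=g'xg^{-1}.\]
Changing $\psi$, or the constant $2$, amounts to rescaling $h'$. The map $x\mapsto x^*$ is an isometry onto the space obtained by exchanging $V$ and $V'$.

A lattice sequence $\La$ in $V$ is \emph{self-dual} if $\{v:h(v,\La(r))\subseteq\mathfrak p_F\}=\La(1-r)$ for all $r$. It defines lattices $\AA_k=\AA_k(\La)$ in $\End_F(V)$, and groups $\wt P(\La)=\AA_0^\times$ and $\wt P^k(\La)=1+\AA_k$, for $k\geq1$. We \emph{rescale} freely, replacing $\La$ by $r\mapsto\La(\lceil r/a\rceil)$; this does not affect the groups and characters attached to a stratum below. In particular, all lattice sequences considered together have the same even period~$e$.

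Given self-dual $\La$ and $\La'$, put
\[\XX_k=\{x\in X: x\La(r)\subseteq\La'(r+k)\text{ for all }r\},\]
and define $\YY_k\subset Y$ likewise. Then $\XX_k^*=\YY_k$, and $\YY_{1-k}$ is the annihilator of $\XX_k$ for the pairing $\psi(T(xy))$.

\subsection{Semisimple characters and types}

We use the language of~\cite{St05}, recalled in~\cite[\S2]{KS}. Let $[\La,n,0,\beta]$ be a semisimple stratum, with splitting $V=\bigoplus_iV^i$. Put $E=F[\beta]$, and let $\wt G_E$ be the centraliser of $\beta$. The stratum defines groups $\wt H^1=1+\HH^1$, $\wt J^1=1+\JJ^1$ and $\wt J=\wt P(\La_E)\wt J^1$, and a set of semisimple characters $\tth$ of $\wt H^1$. We need the following facts from~\cite[\S3]{St05} and~\cite[\S5]{St08}.
\begin{enumerate}
\item[(S1)] We have $\wt P^{\lfloor(n+1)/2\rfloor}(\La)\subseteq\wt J^1$ and $\wt P^{\lfloor n/2\rfloor+1}(\La)\subseteq\wt H^1$, if $n>0$. On the latter group $\tth$ equals $\psi_\beta:1+a\mapsto\psi(T(\beta a))$. The group $\wt J$ normalises $\tth$, whose intertwining is $\wt J^1\wt G_E\wt J^1$.
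\item[(S2)] For a decomposition of $V$ into $E$-submodules which splits $\La$, the groups $\wt H^1$ and $\wt J^1$ have Iwahori decompositions. Their diagonal factors are the groups of the restricted strata. The character $\tth$ is trivial on the unipotent parts, and semisimple on the diagonal factors.
\item[(S3)] If $\Up$ is another $\mathfrak o_E$-lattice sequence, there is a unique semisimple character for $(\Up,\beta)$ which is intertwined with $\tth$ by all of $\wt G_E$, called the \emph{transfer}. By uniqueness, transfer commutes with the restrictions in (S2), and with passing from $(\beta,\tth)$ to $(-\beta,\tth^{-1})$.
\item[(S4)] If $\La_U$ is a lattice sequence in another space $U$, then $\tth$ extends uniquely to a semisimple character $\tth\oplus1$ for $[\La\oplus\La_U,n,0,\beta\oplus0]$. This follows by induction along a defining sequence, replacing each approximation $\gamma$ by $\gamma\oplus0$ and using~\cite[Lemma~3.15]{St05}.
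\end{enumerate}

If the stratum is self-dual and $\tth$ is $\sigma$-invariant, its restriction $\theta$ to $H^1$ is a \emph{self-dual semisimple character}. The form $\theta([\cdot,\cdot])$ makes $J^1/H^1$ a symplectic $\mathbb F_p$-space. There is a unique irreducible representation $\eta$ of $J^1$ containing $\theta$, and its dimension is $[J^1:H^1]^{1/2}$. Put $M=J/J^1\simeq P(\La_E)/P^1(\La_E)$.

Suppose now that the stratum is \emph{skew}, that is, the $V^i$ are also orthogonal. We call $\La$ \emph{maximal} if it defines a maximal self-dual hereditary order in $\End_E(V)$; then $M$ is a product of finite isometry groups. In this case the \emph{$\beta$-extensions} of $\eta$ are certain extensions to $J$, which are permuted simply transitively by the characters of $M$ trivial on $p$-elements~\cite[Theorem~5.1]{KS}. Since $\dim\eta$ is a power of $p$, exactly one $\beta$-extension has determinant of $p$-power order. \emph{We always denote this one by $\kappa$.} The functor $\kappa\otimes-$ identifies representations of $M$ with $\eta$-isotypic representations of $J$.

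The next theorem collects the asymmetric intertwining results that we use.

\begin{thm}[{\cite[Theorem~4.1, Remark~4.4, Lemmas~7.1 and~2.12]{KS}}]\label{asym}
Let $\Up$ be a self-dual $\mathfrak o_E$-lattice sequence, and let $\eta_\Up$ be the representation of $J^1_\Up$ attached to the transfer of $\theta$.
\begin{enumerate}
\item The intertwining of $\eta$ with $\eta_\Up$ in $G$ is $J^1_\Up G_EJ^1$, and $\Hom_{J^1_\Up\cap J^1}(\eta_\Up,\eta)$ is one-dimensional.
\item If $\La$ is maximal, this line equals $\Hom_{J^1_\Up\cap J}(\eta_\Up,\kappa)$. Consequently, for any representation $\zeta$ of $M$,
\[\Hom_{J^1_\Up\cap J}(\eta_\Up,\kappa\otimes\zeta)\simeq\zeta^{J^1_\Up\cap J}.\]
\end{enumerate}
\end{thm}

\subsection{Coprime actions}

If $g$ permutes a finite set $\Sigma$, we write $\sgn(g\,|\,\Sigma)$ for the sign of the permutation. For a linear map of a vector space over a finite field of odd order, this sign is the quadratic character of the determinant (Frobenius--Zolotarev). In particular, it is $1$ for a symplectic map.

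\begin{lemma}\label{coprime}
Let $g$ be an automorphism of a pro-$p$ group $P$, of finite order prime to $p$, and let $Q'\subseteq Q$ be $g$-stable open subgroups of $P$.
\begin{enumerate}
\item Every $g$-stable coset in $P/Q$ contains a fixed point of $g$.
\item If $g^2=1$, a $g$-invariant character of $P$ which is trivial on the fixed points of $g$ is trivial.
\item We have $\sgn(g\,|\,P/Q')=\sgn(g\,|\,P/Q)\sgn(g\,|\,Q/Q')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Glauberman's lemma. For (ii), let $x\in P$ and let $u$ be the square root of $g(x)^{-1}x$. Then $g(u)=u^{-1}$, and $xu^{-1}$ is fixed. An invariant character takes the value $\pm1$ on $u$, hence the value $1$.

For (iii), consider a cycle of length $k$ in $P/Q$. By (i), the action of $g^k$ on a fibre above it is isomorphic to its action on $Q/Q'$. Since $|Q/Q'|$ is odd, the points above the cycle contribute $(-1)^{k-1}\sgn(g\,|\,Q/Q')^k$. Now multiply over the cycles, noting that $|P/Q|$ is odd.
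\end{proof}

\subsection{The Weil representation}\label{weil}

Let $\mathbf W$ be a symplectic $F_0$-space. Let $\omega$ be its Heisenberg representation, with operators satisfying $\rho(u)\rho(v)=\psi(\tfrac12\langle u,v\rangle)\rho(u+v)$. Let $\BB$ be a lattice whose annihilator satisfies $\mathfrak p_0\BB\subseteq\BB^\perp\subseteq\BB$. The space $\ob$ of $\rho(\BB^\perp)$-fixed vectors is the Heisenberg representation of the finite symplectic space $\BB/\BB^\perp$, and
\[\omega=\bigoplus_{\xi\in\mathbf W/\BB}\omega_\xi,\qquad\omega_\xi=\rho(\xi)\ob .\]

The finite symplectic group acts on $\ob$ by its Weil representation~\cite[Theorem~2.4]{Ge}, which is defined over $\mathbb Z[1/p,\mu_p]$ and hence over $R$. This representation is multiplicative in orthogonal sums. An element $g$ stabilising an isotropic subspace $Z$ acts on the $\rho(Z)$-fixed vectors by $\sgn(g\,|\,Z)$ times the Weil representation for $Z^\perp/Z$. The determinant is trivial on elements of order prime to $p$, because the abelianisation of the symplectic group is a $p$-group.

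The stabiliser of $\BB$ in $\operatorname{Sp}(\mathbf W)$ now acts on $\omega$ by $g\rho(\xi)v=\rho(g\xi)gv$, for $v\in\ob$. We call this the \emph{lattice action}. If $g\xi-\xi\in\BB$, then
\begin{equation}\label{action}
g\rho(\xi)v=\psi_\xi(g)\,\rho(\xi)\rho(g\xi-\xi)gv,\qquad\text{where }\psi_\xi(g)=\psi(-\tfrac12\langle\xi,g\xi\rangle).
\end{equation}
For our dual pair we take $\mathbf W=W$ and $\BB=\XX_0$, so that $\BB^\perp=\XX_1$. This gives an action of $P(\La)\times P(\La')$ on $\omega$, in which $P^1(\La)\times P^1(\La')$ fixes $\ob$ pointwise.

\section{The Weil representation via fixed points}

\subsection{Supports}

In the setting of Section~\ref{weil}, let $P$ be a closed pro-$p$ subgroup of the stabiliser of $\BB$, acting trivially on $\BB/\BB^\perp$, and let $\chi$ be a character of $P$. For $\xi\in\mathbf W$, let $P_\xi$ be the stabiliser of $\xi+\BB^\perp$. By~\eqref{action}, it acts on $\omega_\xi$ by the character $\psi_\xi$. We say that $\xi$ \emph{supports} $\chi$ if $\chi=\psi_\xi$ on $P_\xi$.

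\begin{lemma}\label{support}
Let $O$ be the $P$-orbit of $\xi$ in $\mathbf W/\BB$. The multiplicity of $\chi$ in $\bigoplus_{\zeta\in O}\omega_\zeta$ is $|O|\dim\ob/[P:P_\xi]$ if $\xi$ supports $\chi$, and is zero otherwise.
\end{lemma}

\begin{proof}
Let $S$ be the stabiliser of $\xi+\BB$. By Frobenius reciprocity, we must find the multiplicity of $\chi|_S$ in $\omega_\xi$. It is zero unless $\xi$ supports $\chi$, so assume that it does. The map $g\mapsto g\xi-\xi$ embeds $S/P_\xi$ in $\BB/\BB^\perp$. By~\eqref{action}, this abelian group acts on $\chi^{-1}\otimes\omega_\xi$ by multiples of the corresponding Heisenberg operators. The operators $\rho(b)$, for $b\in\BB$, therefore permute the eigenspaces of all its characters transitively. So each eigenspace has dimension $\dim\ob/[S:P_\xi]$.
\end{proof}

\subsection{The general linear pair}

Put $\wt W=X\oplus Y$, with
\[\langle(x,y),(x',y')\rangle=T(xy')-T(x'y),\qquad(g,g')\cdot(x,y)=(g'xg^{-1},gyg'^{-1}),\]
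for $(g,g')\in\wt G\times\wt G'$. The involution $\sigma(x,y)=(-y^*,x^*)$ preserves the form, and is compatible with the involution of $\wt G\times\wt G'$. We identify $W$ isometrically with its fixed space, by $x\mapsto(x,x^*)$. The lattice $\wt\BB=\XX_0\oplus\YY_0$ has annihilator $\XX_1\oplus\YY_1$. Both are $\sigma$-stable, with fixed points $\BB$ and $\BB^\perp$ respectively.

\begin{prop}\label{fixed}
Let $\wt P$ be a $\sigma$-stable open subgroup of $\wt P^1(\La)\times\wt P^1(\La')$. Let $\wt\chi$ be a $\sigma$-invariant character of $\wt P$, with restriction $\chi$ to $P$.
\begin{enumerate}
\item An element $\xi\in W$ supports $\chi$ if and only if, as an element of $\wt W$, it supports $\wt\chi$.
\item In that case, there is a non-empty open set of $z\in\xi+\XX_0$ such that $\wt\chi(g,g')=1$ whenever $(g,g')\in\wt P$ and $g'z=zg$.
\end{enumerate}
\end{prop}

\begin{proof}
The group $\wt P_\xi$ is $\sigma$-stable, with fixed points $P_\xi$. Its character $\psi_\xi$ is $\sigma$-invariant, and restricts to the character of the same name on $P_\xi$. So (i) follows from Lemma~\ref{coprime}(ii).

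For (ii), realise the Heisenberg representation of $\wt W$ on $C_c^\infty(X)$, by
\[\rho(x,0)f(z)=f(z-x),\qquad\rho(0,y)f(z)=\psi(-T(zy))f(z).\]
The $\wt\BB^\perp$-fixed vectors are the functions on $\XX_0/\XX_1$. The linear action of $\wt P$ on $C_c^\infty(X)$ fixes them, so it is the lattice action. The summand indexed by $(x,y)$ consists of functions supported in $x+\XX_0$. By (i) and Lemma~\ref{support}, there is a non-zero $\wt\chi$-eigenfunction supported in $\wt P\cdot(\xi+\XX_0)$. Its support is open and $\wt P$-stable, so it meets $\xi+\XX_0$. The character $\wt\chi$ is trivial on the stabiliser of any point of this support.
\end{proof}

\subsection{Intertwining}

\begin{thm}\label{endo}
Let $\theta,\theta'$ be self-dual semisimple characters for $V,V'$, and suppose that $\theta\otimes\theta'$ occurs in $\omega$. Assume, by symmetry, that $\dim V\leq\dim V'$. Then there are a space $U$ with a lattice sequence, and an isomorphism $V\oplus U\to V'$, which intertwines $\tth\oplus1$ with $\tth'^{-1}$. Consequently, there is a dimension-preserving bijection between the non-null simple blocks of $\tth$ and of $\tth'^{-1}$, under which corresponding simple characters intertwine.
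\end{thm}

\begin{proof}
Some $\xi$ supports $\theta\otimes\theta'$, by Lemma~\ref{support}. Injective maps are dense in $X$. So Proposition~\ref{fixed} gives an injective $z$ such that $\tth(g)\tth'(g')=1$ whenever $(g,g')\in\wt H^1\times\wt H'^1$ and $g'z=zg$. Use $z$ to identify $V'$ with $V\oplus U$, and choose a lattice sequence $\La_U$ in $U$.

Let $\wt H^1_U$ be the domain of $\tth\oplus1$, and let $N$ be its unipotent part lying in $1+\Hom_F(V,U)$. Multiplying $\La_U$ by a high power of a uniformiser makes $N$ as small as we please, so we may assume that $N\subseteq\ker\tth'$.

Let $k\in\wt H^1_U\cap\wt H'^1$. By (S2), we have $k=g'u$, with $u\in N$ and $g'\in\wt H^1_U$ preserving $V$. Then $g'\in\wt H'^1$, and $g=g'|_V$ lies in $\wt H^1$. Hence
\[(\tth\oplus1)(k)=\tth(g)=\tth'(g')^{-1}=\tth'(k)^{-1},\]
which is the first assertion.

By~\cite[Theorem~10.1]{SS}, if two semisimple characters intertwine, then their simple blocks are in a dimension-preserving bijection under which the simple characters intertwine. A non-null simple character contains a fundamental stratum, so it cannot correspond to a null one.
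\end{proof}

\section{Lifting semisimple characters}\label{lifting}

Fix a skew semisimple stratum $[\La,n,0,\beta]$ in $\End_F(V)$ and a self-dual semisimple character $\theta$. We do not assume in this section that $\La$ is maximal.

\subsection{Grouping blocks by valuation}

After rescaling, the valuation $-n_i$ of each non-zero $\beta_i$ is even. For $m>0$, let $V_m$ be the sum of the $V^i$ with $n_i=2m$, and let $V_0=\ker\beta$. A subscript $m$ denotes restriction to $V_m$. Thus, for $m>0$, we have $\beta_m\La_m(r)=\La_m(r-2m)$ and, by (S1),
\[\wt P^m(\La_m)\subseteq\wt J^1_m,\qquad\wt P^{m+1}(\La_m)\subseteq\wt H^1_m.\]
A superscript $lm$ denotes the block of maps from the $m$th summand to the $l$th. Unadorned products over $m$ run over $m>0$. Define groups $\wt K=1+\KK$ and $\wt K^+=1+\KK^+$ by
\[\KK=\bigoplus_{l,m\geq0}\AA^{lm}_{\max(l,m,1)},\qquad\KK^+=\bigoplus_{l,m\geq0}\AA^{lm}_{\max(l,m)+1}.\]
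They are normalised by the block diagonal elements of $\wt P(\La)$.

\begin{lemma}\label{blocks}
\begin{enumerate}
\item For $l\neq m$, the $lm$-blocks of $\JJ^1$ and $\HH^1$ are those of $\KK$ and $\KK^+$. Hence $\wt J^1=\wt K\prod\wt J^1_m$ and $\wt H^1=\wt K^+\prod\wt H^1_m$, and $\tth=\psi_\beta$ on $\wt K^+$.
\item Let $m>0$. Then $j\beta_mj^{-1}-\beta_m$ lies in $\AA_{-m}(\La_m)$ for $j\in\wt J^1_m$, and in $\AA_{1-m}(\La_m)$ for $j\in\wt H^1_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $n_j=0$ for a null block. We show that, if $n_i>n_j$, the $ij$- and $ji$-blocks of $\HH$ are those of $\AA_{\lfloor n_i/2\rfloor+1}$. By definition,
\[\HH(\beta)=(\AA_0\cap\End_E(V))+(\HH(\gamma)\cap\AA_{\lfloor r/2\rfloor+1}),\]
where $-r$ is the critical exponent and $\gamma$ is a block diagonal semisimple approximation to $\beta$ at level~$r$. The first summand has no $ij$- or $ji$-block, and $r$ is at most every non-zero $n_k$. If $n_i=r$, then $\gamma$ vanishes on $V^i\oplus V^j$, where $\HH(\gamma)$ is therefore $\AA_0$. If $n_i>r$, then $\gamma$ has valuation $-n_i$ on $V^i$ and greater valuation on $V^j$, and we conclude by induction. The proof for $\JJ$ is the same, with $\lfloor(r+1)/2\rfloor$ in place of $\lfloor r/2\rfloor+1$. The remaining assertions follow from (S1) and (S2).

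(ii) The group $\wt J^1_m$ normalises the character $\psi_\beta$ of $\wt P^{m+1}(\La_m)$, which gives the first claim. Now let $j\in\wt H^1_m$ and $a\in\AA_m(\La_m)$. Then $1+a$ normalises $\tth_m$, and the commutator $[j,1+a]$ lies in $\wt P^{m+1}(\La_m)$. So
\[1=\tth_m([j,1+a])=\psi\bigl(T(\beta_m(jaj^{-1}-a))\bigr).\]
As $a$ is arbitrary, $j^{-1}\beta_mj-\beta_m\in\AA_{1-m}(\La_m)$.
\end{proof}

\subsection{The lifted data}

Put $V_+=\bigoplus_{m>0}V_m$. Let $V'_m$ and $V'_+$ be the spaces $V_m$ and $V_+$, with
\[h'(v,v')=h(\beta v,v'),\qquad\La'_m(r)=\La_m(r+m).\]
This form is $(-\varepsilon)$-hermitian, and $\La'_m$ is self-dual for it. Choose any $(-\varepsilon)$-hermitian space $V'_0$ with a self-dual lattice sequence $\La'_0$. Put
\[V'=V'_+\perp V'_0,\qquad\La'=\bigoplus_{m\geq0}\La'_m,\qquad\beta'=(-\beta|_{V_+})\oplus0 .\]
Then $[\La',n,0,\beta']$ is a skew semisimple stratum. Since the shifts depend on $m$, the sequences $\La$ and $\La'$ are in general not conjugate on $V_+$, even up to translation.

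Let $\tth'$ be obtained by restricting $\tth^{-1}$ to $V_+$, transferring to $\La'$, and extending as in (S4). For $m>0$ we have $\wt H'^1_m=\wt H^1_m$, $\wt J'^1_m=\wt J^1_m$ and $\tth'_m=\tth_m^{-1}$. On $\GL(V_m)$, the involution defined by $h'$ is $g\mapsto\beta_m^{-1}\sigma(g)\beta_m$, and $\beta_m$ normalises $\tth_m$. By (S2), it follows that $\tth'$ is self-dual. We call its restriction $\theta'$ the \emph{lift} of $\theta$. By (S3), lifting commutes with transfer.

Let $w\in W$ be the identity on $V_+$ and zero on $V_0$. Its $mm$-block has valuation $-m$, and
\[w^*w=-\beta,\qquad ww^*=\beta'.\]
The decomposition $W=\bigoplus X^{lm}$ is orthogonal. Accordingly $\ob=\ob_0\otimes\ob_1$, where $\ob_0$ belongs to the block $X^{00}$ and $\ob_1$ to the sum of the others.

\subsection{The orbit of $w$}

Put $\cH=H^1\times H'^1$, $\cJ^1=J^1\times J'^1$ and $\cJ=J\times J'$. Let $S^1$ be the stabiliser in $\cJ^1$ of $w+\BB$; recall that $\cH_w$ is the stabiliser in $\cH$ of $w+\BB^\perp$.

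\begin{prop}\label{orbit}
\begin{enumerate}
\item The inclusion of $G$ in $G\times G'$ induces bijections
\[\prod J^1_m/P^m(\La_m)\to\cJ^1/S^1,\qquad\prod H^1_m/P^{m+1}(\La_m)\to\cH/\cH_w ,\]
and similarly for $G'$.
\item The element $w$ supports $\theta\otimes\theta'$.
\item The multiplicity of $\eta\otimes\eta'$ in $\bigoplus_{\xi\in\cJ^1w}\omega_\xi$ is $\dim\ob_0$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) We work in $\wt W$, with the point $(w,w^*)$. Comparing valuations block by block, we see that $\wt K\times\wt K'$ stabilises this point modulo $\wt\BB$, and that $\wt K^+\times\wt K'^+$ stabilises it modulo $\wt\BB^\perp$.

For $j\in\prod\wt J^1_m$, the diagonal element $\Delta(j)=(j,j)$ sends $(w,w^*)$ to $(w,jw^*j^{-1})$. We have $\YY_k^{mm}=\AA_{k-m}(\La_m)$. So, by Lemma~\ref{blocks}(ii), $\Delta(j)$ stabilises our point modulo $\wt\BB$, and modulo $\wt\BB^\perp$ if $j\in\prod\wt H^1_m$. On the other hand, $(j,1)$ stabilises it modulo $\wt\BB$ if and only if $j\in\prod\wt P^m(\La_m)$, and modulo $\wt\BB^\perp$ if and only if $j\in\prod\wt P^{m+1}(\La_m)$.

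With Lemma~\ref{blocks}(i), this gives the analogues of the two bijections for the general linear pair, together with the equality
\begin{equation}\label{stab}
\wt\cH_w=\Delta\Bigl(\prod\wt H^1_m\Bigr)\cdot(\wt K^+\times\wt K'^+).
\end{equation}
The bijections are $\sigma$-equivariant, and we take fixed points using Lemma~\ref{coprime}(i).

(ii) It is enough to compare the characters $\tth\otimes\tth'$ and $\psi_w$ on each factor of~\eqref{stab}. On $\Delta(j)$ the first is $\tth(j)\tth(j)^{-1}=1$. The second is also $1$, because $T(jw^*j^{-1})=T(w^*)$. For $g=1+a\in\wt K^+$, we have $g-g^{-1}\equiv2a$ modulo $\KK^+\KK^+$, so
\[\psi_w(g,1)=\psi\bigl(-\tfrac12T(w^*w(g-g^{-1}))\bigr)=\psi_\beta(g)=\tth(g).\]
Likewise, for $g'\in\wt K'^+$, we get $\psi_w(1,g')=\psi(\tfrac12T(ww^*(g'-g'^{-1})))=\psi_{\beta'}(g')=\tth'(g')$.

(iii) Put
\[a_m=[J^1_m:H^1_m],\qquad p_m=[P^m(\La_m):P^{m+1}(\La_m)],\qquad b_{lm}=[\XX_0^{lm}:\XX_1^{lm}],\]
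and define $a'_m,p'_m$ similarly. Since $\cJ^1$ normalises $\theta\otimes\theta'$, every point of $\cJ^1w$ supports it. By Lemma~\ref{support} and (i), its multiplicity in $\bigoplus_{\xi\in\cJ^1w}\omega_\xi$ is
\[\mu=\dim\ob\cdot\frac{[\cJ^1:S^1]}{[\cH:\cH_w]}=\dim\ob\prod\frac{a_m}{p_m}=\dim\ob\prod\frac{a'_m}{p'_m}.\]
Also $(\dim\ob)^2=\prod_{l,m\geq0}b_{lm}$.

The involution exchanges the $lm$- and $ml$-blocks of $\JJ^1/\HH^1$. For $l>m\geq0$, composition with $w$ identifies $\AA_l^{lm}/\AA_{l+1}^{lm}$ with $\XX_0^{lm}/\XX_1^{lm}$, and $\AA'^{ml}_l/\AA'^{ml}_{l+1}$ with $\XX_0^{ml}/\XX_1^{ml}$. So Lemma~\ref{blocks}(i) gives
\[(\dim\eta\dim\eta')^2=\prod a_ma'_m\cdot\prod_{l\neq m}b_{lm}.\]
The square of the required multiplicity is therefore $b_{00}\prod b_{mm}/(p_mp'_m)$.

It remains to show that $b_{mm}=p_mp'_m$. Write $\operatorname{gr}_k=\AA_k(\La_m)/\AA_{k+1}(\La_m)$, and split it into its symmetric and skew parts $\operatorname{gr}_k^\pm$ for $h$. Then $b_{mm}=|\operatorname{gr}_m|$ and $p_m=|\operatorname{gr}_m^-|$. An endomorphism $a$ of $V_m$ is skew for $h'$ if and only if $\beta_ma$ is symmetric for $h$, so $p'_m=|\operatorname{gr}^+_{-m}|$. Finally, $\operatorname{gr}^+_{-m}$ is dual to $\operatorname{gr}^+_m$ under the trace pairing.
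\end{proof}

We also need a converse for block diagonal translates of $w$.

\begin{lemma}\label{converse}
Let $j=(j_m)\in\prod P(\La_m)$. If $(j,1)\cdot w$ supports $\theta\otimes\theta'$, then $j\in J$.
\end{lemma}

\begin{proof}
The element $(j,1)\cdot w$ is block diagonal. Restricting to $H^1_m\times H'^1_m$, we see that its block $j_m^{-1}$ supports $\theta_m\otimes\theta'_m$ for the dual pair $(V_m,V'_m)$. By Proposition~\ref{fixed}(ii), some $z\in j_m^{-1}+\AA_m(\La_m)$ satisfies $\tth_m(zgz^{-1})=\tth_m(g)$ whenever both sides are defined. Thus $z$ intertwines $\tth_m$ and lies in $\wt P(\La_m)$, so $z\in\wt J_m$ by (S1). Since $\wt P^m(\La_m)\subseteq\wt J_m$, we get $j_m\in\wt J_m$.
\end{proof}

\section{$\beta$-extensions and reduction to level zero}

We keep the notation of Section~\ref{lifting}, and now assume that $\La$ and $\La'_0$ are maximal. The centralisers of $\beta$ in $\U(V_+)$ and in $\U(V'_+)$ are the same subgroup of $\GL(V_+)$. Hence $\La'$ is maximal, and
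\[P(\La_E)=P_+\times P(\La_0),\qquad P(\La'_E)=P_+\times P(\La'_0),\]
for the same group $P_+$. We write $M=M_+\times M_0$ and $M'=M_+\times M'_0$ accordingly. Conjugation defines a character of $M_+$, of order at most two:
\begin{equation}\label{sg}
\sg_\beta(g)=\prod_{m>0}\sgn\bigl(g\,\big|\,P^m(\La_m)/P^{m+1}(\La_m)\bigr).
\end{equation}

The group $D=\Delta(P_+)\times P(\La_0)\times P(\La'_0)$ fixes $w$. Let $S$ be the stabiliser of $w+\BB$ in $\cJ$. If $(g,g')\in S$, then $g'w-wg\in\XX_0$, so the $mm$-blocks of $g$ and $g'$ agree modulo $\AA_1$ for each $m>0$. Hence
\[S=DS^1,\qquad S/S^1\simeq M_+\times M_0\times M_0'.\]

For $s=(g,g')\in S^1$, the $00$-block of $sw-w$ is $\sum_{m>0}g'^{\,0m}w^{mm}(g^{-1})^{m0}$. This lies in $\XX_1$, by Lemma~\ref{blocks}(i). So, by~\eqref{action}, we have an isomorphism of representations of $S$
\[\omega_w\simeq\ob_0\otimes\ob_1 .\]
Here $S$ acts on $\ob_0$ through the finite Weil representation of $M_0\times M'_0$. On $\ob_1$, the group $D$ acts by the finite Weil representation, and $S^1$ acts by multiples of Heisenberg operators. By Proposition~\ref{orbit}(iii) and Frobenius reciprocity,
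\[\cL=\Hom_{S^1}(\kappa\otimes\kappa',\ob_1)\]
is a line. Let $\chi$ be the character by which $S/S^1$ acts on it. We compute $\chi$ separately on $p$-elements and on elements of order prime to~$p$.

\begin{lemma}\label{ppart}
The character $\chi$ is trivial on $p$-elements.
\end{lemma}

\begin{proof}
We compare $\La$ with a nearby lattice sequence $\Ga$. Rescale by a large integer, and choose Witt bases over $E$ splitting $\La$, and a Witt basis splitting $\La'_0$. Change the valuations of the isotropic basis vectors by small distinct integers, with opposite changes on dual vectors. This gives self-dual sequences $\Ga$ and $\Ga'_0$, from which we form $\Ga'$ as in Section~\ref{lifting}. They satisfy
\[P^1(\La)\subseteq P^1(\Ga)\subseteq P(\La),\qquad\XX_1\subseteq\XX_1(\Ga)\subseteq\XX_0(\Ga)\subseteq\XX_0,\]
and similarly for $\Ga'$. Moreover, the images of $P^1(\Ga_E)$ and $P^1(\Ga'_E)$ are Sylow $p$-subgroups $U=U_+\times U_0$ of $M$ and $U'=U_+\times U'_0$ of $M'$. We mark with $\Ga$ the objects attached to $(\Ga,\Ga')$ and the transfers of $\theta,\theta'$.

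We have $\ob(\Ga)\subseteq\ob_0(\Ga)\otimes\ob_1\subseteq\ob$. By Section~\ref{weil}, the group $\mathcal P=P^1(\Ga)\times P^1(\Ga')$ fixes $\ob(\Ga)$ pointwise, so its two lattice actions coincide. Put $\mathcal Q=\cJ\cap\mathcal P$; this is the inverse image of $U\times U'$ in $\cJ$.

Apply Proposition~\ref{orbit} to $(\Ga,\Ga')$. It gives a copy $N$ of $\eta_\Ga\otimes\eta'_{\Ga'}$ with
\[N\subseteq\sum_j(j,1)\,\rho(w)\ob(\Ga),\qquad j\in\prod J^1_{\Ga,m}.\]
Let $\mathbf e$ be the projector onto the $\theta\otimes\theta'$-isotypic part of $\omega$. We claim that $\mathbf eN\neq0$. The representation $\ind_{\cJ^1_\Ga}^{\mathcal P}N$ is irreducible, since the intertwining of $N$ in $\mathcal P$ is $\cJ^1_\Ga$. It therefore embeds in $\omega$, and the $\cH$-span of $N$ is $\ind_{\cH\cap\cJ^1_\Ga}^{\cH}N$. By Theorem~\ref{asym}(i), this contains $\theta\otimes\theta'$, which proves the claim.

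By Lemmas~\ref{support} and~\ref{converse}, the projector $\mathbf e$ kills the term indexed by $j$ unless $(j,1)\in\mathcal Q$. Hence $\mathbf eN$ lies in the $\mathcal Q$-span of
\[Z=\rho(w)(\ob_0(\Ga)\otimes\ob_1).\]
As $Z$ is an $(S\cap\mathcal Q)$-stable subspace of $\omega_w$, this span is $\ind_{S\cap\mathcal Q}^{\mathcal Q}Z$. Its $\theta\otimes\theta'$-isotypic part is $(\kappa\otimes\kappa')\otimes\zeta$, where
\[\zeta=\ind_{\Delta(U_+)\times U_0\times U'_0}^{U\times U'}\bigl(\ob_0(\Ga)\otimes\chi\bigr).\]

Now $\mathbf e$ commutes with $\cJ^1_\Ga\cap\cJ$, a subgroup of $\mathcal Q$ which maps onto $U\times U'$. So it gives a non-zero map $\eta_\Ga\otimes\eta'_{\Ga'}\to(\kappa\otimes\kappa')\otimes\zeta$, equivariant for this subgroup. By Theorem~\ref{asym}(ii), applied to both factors, $\zeta$ has a non-zero $U\times U'$-fixed vector. (To apply it, one may first induce $\zeta$ to $M\times M'$ and argue with the summand $\zeta$; the isomorphism there is the tensor product with a fixed intertwining operator.) Since $U_0\times U_0'$ acts trivially on $\ob_0(\Ga)$, Frobenius reciprocity shows that $\chi$ is trivial on $\Delta(U_+)\times U_0\times U'_0$. This is a Sylow $p$-subgroup of $S/S^1$.
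\end{proof}

\begin{lemma}\label{primepart}
If $g\in D$ has finite order prime to $p$, with component $g_+\in P_+$, then $\chi(g)=\sg_\beta(g_+)$.
\end{lemma}

\begin{proof}
Consider the representation $\mathcal E=\Hom_R(\kappa\otimes\kappa',\ob_1)$ of $S$, whose space of $S^1$-fixed vectors is $\cL$. By the normalisation of $\kappa$ and $\kappa'$, and by Section~\ref{weil}, we have $\det(g\,|\,\mathcal E)=1$. We compute this determinant in a second way.

The group $\cJ^1$, together with the Heisenberg operators on $\ob_1$, generates a finite $p$-group $\mathcal G$ of operators on $\mathcal E$, normalised by $g$. It acts irreducibly. Modulo scalars, it is the symplectic $\mathbb F_p$-space
\[\mathbb V=\cJ^1/\cH\ \oplus\bigoplus_{(l,m)\neq(0,0)}\XX_0^{lm}/\XX_1^{lm}.\]
An element $s\in S^1$ acts by a multiple of the operator indexed by $(s\cH,sw-w)$. These indices form a subgroup $I\simeq S^1/\cH_w$ of $\mathbb V$. Since the fixed space $\cL$ is a line, $I$ is Lagrangian, and
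\[\mathcal E=\bigoplus_{u\in\mathbb V/I}u\cL .\]

The element $g$ permutes these lines. If $g^k$ fixes a class in $\mathbb V/I$, then by Lemma~\ref{coprime}(i) the class has a representative in $\mathcal G$ commuting with $g^k$. So $g^k$ acts on the corresponding line by $\chi(g)^k$. It follows that
\[1=\det(g\,|\,\mathcal E)=\chi(g)^{\dim\mathcal E}\sgn(g\,|\,\mathbb V/I).\]
Now $\dim\mathcal E$ is a power of the odd prime $p$, and $\chi(g)$ has order prime to $p$. Hence $\chi(g)=\sgn(g\,|\,\mathbb V/I)$.

Signs on the symplectic spaces $\mathbb V$, $\cJ^1/\cH$ and $J^1_m/H^1_m$ are trivial. Omitting $g$ from the notation, and using Lemma~\ref{coprime}(iii) and Proposition~\ref{orbit}(i), we obtain
\begin{align*}
\chi(g)&=\sgn(S^1/\cH_w)=\sgn(\cJ^1/S^1)\sgn(\cH/\cH_w)\\
&=\prod\sgn\bigl(J^1_m/P^m(\La_m)\bigr)\sgn\bigl(H^1_m/P^{m+1}(\La_m)\bigr)\\
&=\prod\sgn\bigl(P^m(\La_m)/P^{m+1}(\La_m)\bigr).\qedhere
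\end{align*}
\end{proof}

\begin{thm}\label{levelzero}
The $\theta\otimes\theta'$-isotypic part of $\bigoplus_{\xi\in\cJ w}\omega_\xi$ is a direct summand of the restriction of $\omega$ to $J\times J'$, isomorphic to
\[(\kappa\otimes\kappa')\otimes\bigl(\ind_{\Delta(M_+)}^{M_+\times M_+}\sg_\beta\bigr)\otimes\ob_0 .\]
\end{thm}

\begin{proof}
Every element of $S/S^1$ of order prime to $p$ lifts to such an element of $D$. So Lemmas~\ref{ppart} and~\ref{primepart} show that $\chi=\sg_\beta$. The sum over the orbit is $\ind_S^\cJ\omega_w$, and it is a direct summand of $\omega$, since $\cJ$ permutes the spaces $\omega_\xi$. Its isotypic part splits off because $\cH$ is a normal pro-$p$ subgroup. Finally,
\[\Hom_{\cJ^1}(\kappa\otimes\kappa',\ind_S^\cJ\omega_w)\simeq\ind_{S/S^1}^{M\times M'}\Hom_{S^1}(\kappa\otimes\kappa',\omega_w)\simeq\ind_{S/S^1}^{M\times M'}(\ob_0\otimes\chi).\qedhere\]
\end{proof}

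\section{Exhaustion}\label{exhaustion}

From now on $R=\CC$. A representation of an isometry group, finite or $p$-adic, is called \emph{cuspidal} if its Jacquet module for the stabiliser of every non-zero totally isotropic subspace vanishes. In particular, the split group $\mathrm O(1,1)$ has no cuspidal representations. A \emph{cuspidal type} is a pair $(J,\kappa\otimes\tau)$ attached to a skew semisimple stratum with $\La$ maximal, where $\tau$ is an irreducible cuspidal representation of~$M$. Thus $M$ has no factor $\mathrm O(1,1)$, which says that $G_E$ has compact centre and that $\La$ defines a vertex of its building. So this is the definition of~\cite[\S11]{KS}, written for the full isometry group.

\subsection{Covers and Witt towers}

Let $\mathbf G,\mathbf G'$ be the inverse images of $G,G'$ in the metaplectic extension of $\operatorname{Sp}(W)$ by $\mu_8$. They commute, and act on $\omega$. The lattice action is given by a splitting of this extension~\cite[Ch.~2, II]{MVW}, which we call the \emph{lattice splitting}. The splitting over a pro-$p$ subgroup is unique. Hence two splittings over $P(\La)$ differ by a character trivial on $p$-elements, and twisting by such a character preserves cuspidal types. Through a splitting, we view a type as a genuine representation of the inverse image $\mathbf J$ of $J$.

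The cover $\mathbf G$ splits over $G$ unless $V$ is symplectic and $\dim V'$ is odd~\cite{Ku94}. (In the unitary case, take the splitting character to be tame of order dividing four.)

Let $\mathbb H$ be a hyperbolic plane. The Weil representation for $V'\perp\mathbb H$ is $\omega\otimes C_c^\infty(V^\vee)$, and $G$ acts linearly on the second factor. As usual, this identifies the covers of $G$ attached to the members of a Witt tower. Write $\Theta_{V'}(\pi)$ for the full theta lift of $\pi$ to $V'$. We use the following two results.

\begin{thm}[{\cite{Ku86}, \cite[Ch.~3, IV.4]{MVW}}]\label{kudla}
Let $\pi$ be an irreducible genuine cuspidal representation of $\mathbf G$. Then $\Theta_{V'}(\pi)$ is non-zero for all large $V'$ in the tower, and is irreducible whenever it is non-zero. It is non-zero and cuspidal exactly when $V'$ is the first occurrence of $\pi$.
\end{thm}

\begin{thm}[{\cite[Theorem~2.2]{AM}}]\label{finite}
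Let $\sv,\sv'_\an$ be spaces forming a dual pair over a finite field of odd order, with $\sv'_\an$ anisotropic. Let $\tau$ be an irreducible cuspidal representation of $\U(\sv)$, and let $t$ be minimal such that $\tau$ occurs in $\ob_{\sv,\sv'_\an}\otimes\CC[\sv^\vee]^{\otimes t}$. Put $\sv'=\sv'_\an\perp\mathbb H^t$ and $\delta=\sgn(\cdot\,|\,\sv)^t$. Then there is a unique irreducible representation $\tau'$ of $\U(\sv')$ such that $\tau\delta\otimes\tau'$ occurs in $\ob_{\sv,\sv'}$, and $\tau'$ is cuspidal.
\end{thm}

The twist appears because, on $\U(\sv)$, we have $\ob_{\sv,\sv'}\simeq\delta\otimes\ob_{\sv,\sv'_\an}\otimes\CC[\sv^\vee]^{\otimes t}$. We call $\sv'$ the \emph{first occurrence} of $\tau$.

\begin{lemma}\label{types}
If $(J,\lambda)$ is a cuspidal type, then $\ind_{\mathbf J}^{\mathbf G}\lambda$ is irreducible and cuspidal. If $\mathbf G$ splits over $G$, every irreducible genuine cuspidal representation of $\mathbf G$ arises in this way.
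\end{lemma}

\begin{proof}
The argument for the first assertion is that of~\cite{St08,KS}; we check that it involves only pro-$p$ groups, over which all splittings agree. Write $\lambda=\kappa\otimes\tau$, and suppose that a lift of $g\in G$ intertwines $\lambda$. Then $g$ intertwines $\eta$, so by Theorem~\ref{asym}(i) we may assume that $g\in G_E$. Put $\Up=g^{-1}\La$. On $J^1_\Up$, the representation $\lambda^g$ is a multiple of $\eta_\Up$. By Theorem~\ref{asym}(ii), $\tau$ has a non-zero vector fixed by $P^1(\Up_E)\cap P(\La_E)$. The image of this group is the unipotent radical of a parabolic subgroup of the identity component of $M$. That parabolic subgroup is proper unless the vertices $\Up$ and $\La$ coincide. As $\tau$ is cuspidal, $g\in P(\La_E)$. So the intertwining of $\lambda$ is $\mathbf J$, and the induced representation is irreducible and cuspidal.

For symplectic and unitary groups, the second assertion is~\cite[Theorem~11.2]{KS} (first proved in~\cite{St08}). For an orthogonal group, the same theorem gives a cuspidal type in the restriction of $\pi$ to $\operatorname{SO}(V)$. Then $\Hom_{J^1}(\kappa,\pi)$ has an irreducible constituent $\tau$ which is cuspidal. So $\pi$ contains $\kappa\otimes\tau$, and is induced from it by the first assertion.
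\end{proof}

\subsection{Theta lifts of cuspidal representations}

A maximal self-dual lattice sequence $\La_0$ in $V_0$ jumps only at multiples of $e/2$. Its \emph{residual spaces} are
\[\sv_j=\La_0(je/2)/\La_0(je/2+1),\qquad j=0,1,\]
with the forms induced by $\varpi_F^{-j}h$, for a uniformiser $\varpi_F$ fixed or negated by $\operatorname{Gal}(F/F_0)$. Then $M_0=\U(\sv_0)\times\U(\sv_1)$, and similarly for $\La_0'$. The space $\XX^{00}_0/\XX_1^{00}$ is the orthogonal sum of the spaces $\Hom(\sv_j,\sv'_j)$, so
\[\ob_0=\ob_{\sv_0,\sv'_0}\otimes\ob_{\sv_1,\sv'_1}.\]
An anisotropic space has a unique self-dual lattice sequence of period $e$, and its residual spaces are anisotropic. For $j=0,1$, let $\mathbb H_j$ be a hyperbolic plane spanned by two isotropic vectors of valuation $je/2$. Adding $\mathbb H_j$ to a space adds a hyperbolic plane to its $j$th residual space.

Fix a Witt tower $\cT$, with its cover $\mathbf G$, and a cuspidal type $(J,\kappa\otimes\tau)$, where
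\[\tau=\tau_+\otimes\tau_0,\qquad\tau_0=\tau_{0,0}\otimes\tau_{0,1}.\]
Let $V'_\an$ be the anisotropic space such that $V'_+\perp V'_\an\in\cT$. We read the type on $\mathbf G$ through the lattice splitting for $V'_+\perp V'_\an$. Apply Theorem~\ref{finite} to $\tau_{0,j}$ and the $j$th residual space of $V'_\an$. This gives integers $t_j$, first occurrences $\sv'_j$, and cuspidal representations $\tau'_{0,j}$. Put
\[V'_0=V'_\an\perp\mathbb H_0^{t_0}\perp\mathbb H_1^{t_1},\qquad\tau'_0=\tau'_{0,0}\otimes\tau'_{0,1},\]
and define a character of $P(\La)$ by
\[\delta(g)=\prod_{j=0,1}\sgn\bigl(g\,\big|\,\La(je/2)/\La(je/2+1)\bigr)^{t_j}.\]
It is trivial on $P^1(\La)$, so it gives a character of $M$, with components $\delta_+$ and $\delta_0$.

\begin{thm}\label{main}
Every irreducible genuine cuspidal representation $\pi$ of $\mathbf G$ is of the form $\ind_{\mathbf J}^{\mathbf G}(\kappa\otimes\tau)$, for a cuspidal type. With the notation above, its first occurrence in $\cT$ is $V'=V'_+\perp V'_0$, of dimension
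\[\dim V_++\dim\sv'_0+\dim\sv'_1 .\]
If types are read through the lattice splitting for $(\La,\La')$, then
\[\pi\simeq\ind_{\mathbf J}^{\mathbf G}\bigl(\kappa\otimes\tau_+\delta_+\otimes\tau_0\delta_0\bigr),\qquad
\Theta_{V'}(\pi)\simeq\ind_{\mathbf J'}^{\mathbf G'}\bigl(\kappa'\otimes(\tau_+\delta_+)^\vee\sg_\beta\otimes\tau'_0\bigr).\]
\end{thm}

\begin{proof}
Suppose first that $\pi$ is induced from a cuspidal type. For the space $\Hom_F(V,\mathbb H_j)$, the finite symplectic space has a $P(\La)$-stable Lagrangian dual to $\La(je/2)/\La(je/2+1)$. By Section~\ref{weil}, the lattice action of $P(\La)$ on $C_c^\infty(V^\vee)$ is therefore the linear action twisted by the sign on this quotient. So the lattice splittings for $V'_+\perp V'_\an$ and for $V'$ differ by $\delta$. This gives the formula for $\pi$; write $\lambda$ for the type appearing in it.

Let $\lambda'$ be the inducing representation in the second formula. By Theorem~\ref{finite}, $\tau'_0$ is cuspidal, and so is $(\tau_+\delta_+)^\vee\sg_\beta$. Hence $(J',\lambda')$ is a cuspidal type, and $\pi'=\ind_{\mathbf J'}^{\mathbf G'}\lambda'$ is irreducible and cuspidal by Lemma~\ref{types}.

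By construction, $\tau_0\delta_0\otimes\tau'_0$ occurs in $\ob_0$. By Frobenius reciprocity, $\tau_+\delta_+\otimes(\tau_+\delta_+)^\vee\sg_\beta$ occurs in $\ind_{\Delta(M_+)}^{M_+\times M_+}\sg_\beta$. Theorem~\ref{levelzero} now shows that $\lambda\otimes\lambda'$ occurs in $\omega$, so $\pi\otimes\pi'$ embeds in $\omega$. Its matrix coefficients are compactly supported, so it is a direct summand, and hence a quotient, of $\omega$. By Theorem~\ref{kudla}, we have $\Theta_{V'}(\pi)\simeq\pi'$, and $V'$ is the first occurrence.

It remains to show that every $\pi$ is induced from a cuspidal type. By Lemma~\ref{types}, we may assume that $V$ is symplectic and $\cT$ is an odd orthogonal tower. Let $\pi'$ be the lift of $\pi$ at its first occurrence. It is a cuspidal representation of a split cover of an orthogonal group, so it is induced from a cuspidal type. By what we have just proved, with the two groups exchanged, the lift of $\pi'$ at its first occurrence in the symplectic tower is also induced from a cuspidal type. But $\pi$ is a cuspidal lift of $\pi'$, so it is this lift, by Theorem~\ref{kudla}.
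\end{proof}

\begin{remark}
Theorem~A is Theorem~\ref{main}, with $\tau\delta$ renamed $\tau$. When $\beta=0$ we recover Pan's description in level zero~\cite{Pan2}. At the other extreme, suppose that $\beta$ is invertible. Then the first occurrence in any tower is $V'_+\perp V'_\an$, so it depends only on the form $h(\beta\,\cdot,\cdot)$.
\end{remark}

\end{document}
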